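\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Wthr}{\varsigma_{\mathrm{wave}}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Wave equation on $2$-step Carnot groups]{$L^p$-bounds for the wave equation on $2$-step Carnot groups: a necessary and sufficient condition for the Euclidean loss of derivatives}
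\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterise the $2$-step Carnot groups on which the wave equation obeys the Miyachi--Peral estimates, that is, loses $(d-1)|1/p-1/2|$ derivatives in $L^p$, where $d$ is the topological dimension. Let $V(T)$ be the integral of the square root of the Jacobian of the sub-Riemannian exponential map over the covectors with horizontal part at most $1$ and central part at most $T$. The estimates hold up to the endpoint if and only if $V$ grows more slowly than every power. The spectrally localised $L^1$-estimate holds at the endpoint if and only if $V$ is bounded, and then the endpoint $L^p$-estimates hold too. We compute the growth of $V$ for all groups of constant rank. We also show that, when the second layer has dimension at most $3$, the non-endpoint estimates hold for every sub-Laplacian unless the group is $N_{3,2}\times\RR^n$.
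\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $G=\RR^{d_1}_x\times\RR^{d_2}_u$ be a $2$-step Carnot group, with product $(x,u)(x',u')=(x+x',u+u'+[x,x']/2)$ and orthonormal coordinates on the first layer. Let $\opL$ be its sub-Laplacian, $d=d_1+d_2$ and $Q=d_1+2d_2$. For $\mu\in\RR^{d_2}$ define the skew-symmetric matrix $J_\mu$ by $J_\mu x\cdot x'=\mu\cdot[x,x']$. For $p\in[1,\infty]$ and $s\ge0$ we consider the following estimates, each understood uniformly in $t\in\RR$.
\begin{itemize}
\item[(W1)] $\|e^{it\sqrt\opL}\chi(|t|\sqrt\opL/\lambda)\|_{p\to p}\lesssim_\chi\lambda^s$ for all $\chi\in C_c^\infty(\RR^+)$ and $\lambda\ge1$.
\item[(W2)] The operators $a(t\sqrt\opL)e^{\pm it\sqrt\opL}$ and $b(t\sqrt\opL)\sin(t\sqrt\opL)/(t\sqrt\opL)$ are uniformly $L^p$-bounded for $a,b$ in bounded subsets of the symbol classes $S^{-s}(\RR)$, $S^{1-s}(\RR)$.
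\item[(W3)] Solutions of $\partial_t^2w=-\opL w$ with Cauchy data $(f,g)$ satisfy
\[
\|w(t)\|_p\lesssim\|(1+t^2\opL)^{s/2}f\|_p+\|t(1+t^2\opL)^{(s-1)/2}g\|_p.
\]
\end{itemize}
Put $s_p=(d-1)|1/p-1/2|$, and let $\Wthr(\opL)$ be the infimum of the $s$ for which (W1) holds with $p=1$.

The critical index is $s_p$ on $\RR^d$ \cite{Mi,Pe} and on compact Riemannian manifolds \cite{SSS}, and it is never smaller for a sub-Laplacian \cite{MMNG}. M\"uller and Stein \cite{MSt} reached $s>s_p$ on Heisenberg groups, and M\"uller and Seeger \cite{MSe} reached the endpoint on groups of Heisenberg type. Our starting point is the theorem of Martini and M\"uller \cite[Theorem 1.1]{MM1}, which gives (W1)--(W3) for $s>s_p$ on M\'etivier groups, where $J_\mu$ is invertible for all $\mu\neq0$. They have since extended it to direct products of M\'etivier and abelian groups \cite{MM2}.

Some hypothesis on $G$ is needed. One has $\Wthr(\opL)=d/2$ on the free group $N_{3,2}$ \cite{WYZ,MM3} and on $N_{3,2}\times\RR^n$ \cite{MM3}. (The note \cite{MM3} also reports overlapping work of S.-C.~Mao and Y.~Zhang, which we have not seen.) Moreover, Yang \cite{Y} has constructed groups whose spectral multiplier threshold exceeds $d/2$ and depends on Diophantine properties of the metric.

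Here we find the exact hypothesis. The sub-Riemannian exponential map is
\[
\Exp(\xi,\mu)=\Big(\gamma(1),\ \tfrac12\int_0^1[\gamma,\dot\gamma]\Big),\qquad \gamma(s)=\int_0^se^{s'J_\mu}\xi\,ds'.
\]
Set
\[
V(T)=\int_{|\mu|\le T}\int_{|\xi|\le1}|\det D\Exp(\xi,\mu)|^{1/2}\,d\xi\,d\mu .
\]
By Proposition \ref{prp:V} there are a rational number $\alpha=\alpha(G)$ and an integer $k\ge0$ with
\begin{equation}\label{eq:alpha}
V(2T)-V(T)\simeq T^\alpha(\log 2T)^k,\qquad T\ge1.
\end{equation}
So $V$ is bounded exactly when $\alpha<0$, and grows more slowly than every power exactly when $\alpha\le0$.

\begin{thm}\label{thm:main}
Let $G$ be any $2$-step Carnot group.
\begin{enumerate}
\item[(i)] Estimates {\rm(W1)--(W3)} hold for all $p\in[1,\infty]$ and all $s>s_p$ if and only if $\alpha\le0$. This is also equivalent to $\Wthr(\opL)=(d-1)/2$.
\item[(ii)] Estimate {\rm(W1)} holds with $s=s_p$ for all $p\in[1,\infty]$ if and only if $\alpha<0$.
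\item[(iii)] If $\alpha<0$, then {\rm(W2)} and {\rm(W3)} hold with $s=s_p$ for $1<p<\infty$, and $a(\sqrt\opL)e^{\pm i\sqrt\opL}$ maps the Hardy space $H^1(G)$ of \cite{FS} into $L^1(G)$ for $a\in S^{-(d-1)/2}(\RR)$.
\end{enumerate}
\end{thm}

This rests on a two-sided bound for $W_\lambda=e^{-i\sqrt\opL}\chi(\sqrt\opL/\lambda)$.

\begin{thm}\label{thm:quant}
There is $c>0$ such that, for all nonzero $\chi\in C_c^\infty(\RR^+)$, all $\epsilon>0$ and all large $\lambda$,
\[
\lambda^{(d-1)/2}\,V(\lambda^c)\lesssim_\chi\|W_\lambda\|_{1\to1}\lesssim_{\chi,\epsilon}\lambda^{(d-1)/2+\epsilon}\,V(\lambda).
\]
If $V$ is bounded, one may take $\epsilon=0$.
\end{thm}

The criterion can often be checked by linear algebra.

\begin{thm}\label{thm:alpha}
Let $r_0=\min_{\mu\ne0}\rk J_\mu$.
\begin{enumerate}
\item[(i)] One always has $\alpha\le(d_2-r_0)/2$.
\item[(ii)] If $\rk J_\mu=r_0$ for all $\mu\neq0$, then $\alpha=(r_1-r_0)/2$. Here $r_1$ is the largest rank, over $\mu\ne0$ and $x\in\ker J_\mu$, of the linear map
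\[
\nu\mapsto\big(J_\nu x,\ \tr(J_\mu J_\nu),\ \tr(J_\mu^3J_\nu),\dots,\ \tr(J_\mu^{r_0-1}J_\nu)\big).
\]
\item[(iii)] If $d_2=3$ and some $J_\mu$ has rank at least $4$, then $\alpha\le0$.
\item[(iv)] For direct products, $V_{G_1\times G_2}\simeq V_{G_1}V_{G_2}$, with $V=1$ for an abelian factor.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:low}
Assume $d_2\le3$, as is the case whenever $d\le7$. Then, whatever the metric, $\Wthr(\opL)=(d-1)/2$ if and only if $G$ is not isomorphic to $N_{3,2}\times\RR^n$ for any $n\geq0$.
\end{cor}

On a M\'etivier group $r_1\le r_0/2$, so $\alpha<0$. Hence we recover the theorems of \cite{MM1,MM2} and add their endpoints. For $N_{3,2}\times\RR^n$ we get $\alpha=1/2$, and our upper bound agrees with \cite{WYZ,MM3}. The borderline case occurs too. The group with brackets $[X_0,X_j]=U_j$, $1\le j\le n$, has $r_0=r_1=2$ when $n\ge2$. Thus, already in dimension $5$, the threshold can be Euclidean while the endpoint $L^1$-estimate fails.

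\begin{rem}
When $\alpha>0$ we obtain only $c\alpha\le\Wthr(\opL)-(d-1)/2\le\alpha$. The upper bound need not be attained: $N_{3,2}\times N_{3,2}$ has $\alpha=1$, while $\Wthr(\opL)\le d/2$ by the multiplier estimates for products in \cite{Ma}. We do not determine the threshold in this case. Nor do we decide the endpoint for $1<p<\infty$ when $\alpha=0$.
\end{rem}

\subsection{Some heuristics}

By stationary phase, a geodesic contributes to the wave kernel an amplitude proportional to $|\det D\Exp|^{-1/2}$. The volume it occupies is proportional to $|\det D\Exp|$. So $V$ is the total mass of the sheets of the wave front, if they do not interfere. For $|\mu|\le\lambda^c$ this can be justified directly. However, $W_\lambda$ involves all $|\mu|\lesssim\lambda$. In that range the Hessian of the phase has eigenvalues of many sizes, and its smaller minors could in principle outweigh its determinant. The main point is that they do not.

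\subsection{Sketch of the proof}

In Section \ref{s:metric} we introduce a metric whose balls are regions where the eigenvalues of $J_\mu$ move by a bounded amount. In Section \ref{s:reg} we show that the Jacobian controls the smaller minors. The reason is that the Hessian of the action is monotone along a suitable curve. This strengthens the classical monotonicity of Jacobi curves \cite{ABB}, and we use it in the manner of a Wegner estimate.

Section \ref{s:osc} bounds the $L^1$-norm of an oscillatory integral with polynomial phase by the minors of its Hessian. The volume estimate there is a variant of Yomdin's quantitative Sard theorem \cite{YC}; see \cite{BGZZ} for another use of semialgebraic geometry for oscillatory integrals. In Section \ref{s:rep} we subordinate the wave propagator to the Schr\"odinger group, following \cite{MSe}, and put the Mehler formula in a form that is valid across caustics. Sections \ref{s:upper}--\ref{s:proofs} prove Theorems \ref{thm:main} and \ref{thm:quant}, and Section \ref{s:alpha} contains the computations of $\alpha$.

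\subsection{Notation}

We write $\RR^+=(0,\infty)$, $D_u=-i\nabla_u$ and $\jb w=(1+w\cdot w)^{1/2}$; the dot product is bilinear. Quadratic forms are identified with symmetric matrices, and $\partial_\nu$ is the derivative in $\mu$ along $\nu$. Constants may depend on $G$ and change from line to line.

\section{Preliminaries}

We use the following known facts.

\begin{itemize}
\item[(F1)] (Remez inequality \cite{BG}.) If $P$ is a polynomial of degree at most $D$, $B\subset\RR^n$ is a convex body and $E\subset B$ has $|E|\ge c|B|$, then $\sup_B|P|\lesssim_{n,D,c}\sup_E|P|$.

\item[(F2)] (Tur\'an--Nazarov inequality \cite{Na}.) Let $h(s)=\sum p_j(s)e^{i\omega_js}$, with real $\omega_j$, be an exponential polynomial of order $n=\sum(1+\deg p_j)$. For a measurable subset $E$ of an interval $I$ one has $\sup_I|h|\le(C|I|/|E|)^{n-1}\sup_E|h|$. (Polynomial coefficients are obtained by letting frequencies merge.) By the Phragm\'en--Lindel\"of principle it follows that, for $s\in\CC$,
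\[
|h(s)|\lesssim_n(1+|s|)^{n}e^{|\Im s|\max|\omega_j|}\sup_{[0,1]}|h|.
\]

\item[(F3)] Call semialgebraic sets and maps \emph{tame} if their complexity is bounded independently of the parameters at hand. Tame families of nonempty sets have tame selections. A compact tame set has a triangulation by boundedly many tame simplices, compatible with given tame subsets. A tame set of dimension at most $k$ in a ball of radius $\varrho$ has $k$-volume $O(\varrho^k)$, and is covered by $O((\varrho/\delta)^k)$ balls of radius $\delta\le\varrho$ \cite{BPR,YC}. Stokes' formula holds for semialgebraic chains \cite{HLTV}.

\item[(F4)] If $f\geq0$ is continuous and semialgebraic, then $\int_{T\le|\mu|\le2T}f$ is a polynomial in globally subanalytic functions of $T$ and their logarithms \cite{CLR}. By Puiseux expansion, it is eventually zero or asymptotic to $cT^\alpha(\log T)^k$, with $\alpha$ rational and $k\ge0$ an integer.

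\item[(F5)] (Hulanicki's theorem; see \cite[Proposition 2.1]{MM1}.) The norm $\|m(\sqrt\opL/\lambda)\|_{1\to1}$ is bounded by a Schwartz seminorm of $m$ on $[0,\infty)$, uniformly in $\lambda>0$.
\end{itemize}

\begin{lem}\label{lem:lin}
Let $H$ be real symmetric, $g$ positive definite, and $\Delta$ complex symmetric with $|\Delta v\cdot v|\lesssim g(v)$ for real $v$. Then $|\det(H+\Delta)|\lesssim|\det(H+ig)|$. The reverse inequality holds if moreover $\Im\Delta\gtrsim g$. Every minor of $H$ is at most $|\det(H+iI)|$ in modulus.
\end{lem}
\begin{proof}
We may assume $g=I$. Then $\|(H+i)^{-1}\|\le1$, and $\Im\Delta\gtrsim I$ gives $\|(H+\Delta)^{-1}\|\lesssim1$. So $(H+i)^{-1}(H+\Delta)$, respectively its inverse, is bounded. Finally, a minor is bounded by a product of singular values.
\end{proof}

\section{The geodesic flow and its Jacobian}

Let $A_\mu=iJ_\mu/2$. This matrix is Hermitian, and its eigenvalues $a_1\le\dots\le a_{d_1}$ are symmetric about $0$. Define
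\[
S^s_\mu=\frac{\sin(sA_\mu)}{A_\mu},\quad F^s_\mu=A_\mu\cot(sA_\mu),\quad \phi^s(x,\mu)=\tfrac12F^s_\mu x\cdot x,\quad H^s=\nabla_\mu^2\phi^s .
\]
These matrices are symmetric, and real for real $s$. We omit $s$ when $s=1$. Note that
\begin{equation}\label{eq:ds}
\phi^s(x,\mu)=s^{-1}\phi(x,s\mu),\qquad \partial_sF^s=-(S^s)^{-2}=-(F^s)^2-A^2 .
\end{equation}
Let $(x,u)$ be the position at time $s$ of the geodesic with initial covector $(e^{-sJ_\mu/2}\xi,\mu)$, and put $\eta=\cos(sA_\mu)\xi$. Then $x=S^s_\mu\xi$ and, where $S^s_\mu$ is invertible,
\begin{equation}\label{eq:gen}
\eta=F^s_\mu x,\qquad u=-\nabla_\mu\phi^s(x,\mu).
\end{equation}
Indeed, the horizontal part $\gamma$ of the geodesic is the critical point of $\frac12\int_0^s(|\dot\gamma|^2-J_\mu\gamma\cdot\dot\gamma)$ among paths from $0$ to $x$. The critical value is $\frac12x\cdot\dot\gamma(s)=\phi^s$, and its $\mu$-gradient is $-\frac12\int_0^s[\gamma,\dot\gamma]$. Consequently
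\begin{equation}\label{eq:J}
\cJ(s,\xi,\mu):=\det\frac{\partial(x,u)}{\partial(\xi,\mu)}=(-1)^{d_2}\det S^s_\mu\,\det H^s(x,\mu)=s^{d_1+3d_2}\cJ(1,\xi,s\mu).
\end{equation}
As $e^{-J_\mu/2}$ is a rotation, $\cJ(1,\cdot,\cdot)$ may replace $\det D\Exp$ in the definition of $V$. Put
\[
\cM(\mu)=\sup\{|\cJ(s,\xi,\mu)|:0\le s\le1,\ |\xi|\le1\}.
\]

Consider the functions of the form $l\cdot e^{sM(\mu)}l'$, where $l,l'$ are constant vectors and the matrix $M(\mu)$ is affine in $\mu$ with purely imaginary spectrum. This class is closed under sums and products (take direct and Kronecker sums). It is also closed under $\int_0^s$ and $\partial_{\mu_j}$ (take block triangular matrices). So $x,u,\eta$, their derivatives, and $\cJ$ are polynomials in $\xi$ with coefficients in this class. In particular they are exponential polynomials in $s$ of bounded order, with real frequencies $O(\jb\mu)$. By (F2) and \eqref{eq:J},
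\begin{gather}
\cM(s\mu)\lesssim (s+s^{-1})^C\cM(\mu)\qquad(s>0),\label{eq:Mdil}\\
|\cJ(s,\xi,\mu)|\lesssim\cM(\mu)\qquad(s,\xi\text{ complex},\ |s-1|\lesssim\jb\mu^{-1},\ |\xi|\lesssim1).\label{eq:Mcx}
\end{gather}

\begin{prp}\label{prp:V}
We have $V(2T)-V(T)\simeq\int_{T\le|\mu|\le2T}\cM^{1/2}$, and \eqref{eq:alpha} holds.
\end{prp}
\begin{proof}
By (F1) and (F2), $\int_{1/2}^1\int_{|\xi|\le1}|\cJ|^{1/2}\,d\xi\,ds\simeq\cM^{1/2}$. Polar coordinates in $\mu$, \eqref{eq:J} and \eqref{eq:Mdil} give the first claim. Likewise $\cM^2\simeq\int_0^\infty\int_{|\xi|\le1}\cJ^2e^{-s}\,d\xi\,ds$. This is a rational function of $\mu$ without real poles, because $\int_0^\infty e^{sM-s}ds=(I-M)^{-1}$. It does not vanish identically, by Sard's theorem and the surjectivity of $\Exp$ in step $2$ \cite[Corollary 12.14]{ABB}. Now apply (F4) to its fourth root.
\end{proof}

\section{A metric on the central frequencies}\label{s:metric}

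Taking matrix entries in an orthonormal eigenbasis of $A_\mu$, set
\[
|\nu|_\mu^2=g_\mu(\nu)=\sum_{j,k}\frac{|(A_\nu)_{jk}|^2}{1+|a_j-a_k|},\qquad g_{\mu,x}(\nu)=g_\mu(\nu)+|A_\nu x|^2 .
\]
We use the same formulas for complex $\nu$. Since $\nu\mapsto A_\nu$ is injective,
\begin{equation}\label{eq:g}
\jb\mu^{-1}|\nu|^2\lesssim g_\mu(\nu)\lesssim|\nu|^2,\qquad g_{s\mu}\le g_\mu\le s\,g_{s\mu}\quad(s\ge1).
\end{equation}

\begin{lem}\label{lem:fc}
Let $0<\delta\le1/2$, and let $\nu\in\CC^{d_2}$ satisfy $|\nu|_\mu\le\delta/4$. Then the spectrum of $A_{\mu+\nu}$ lies in the $\delta$-neighbourhood $U\subset\CC$ of that of $A_\mu$. If $h$ is holomorphic near $\overline U$, $b\in\RR$ and $\sigma\in\{0,1/2\}$, then
\[
\|\jb{A_\mu-b}^\sigma h(A_{\mu+\nu})\jb{A_\mu-b}^\sigma\|\lesssim_\delta\sup_{w\in U}(1+|w-b|)^{2\sigma}|h(w)|.
\]
Moreover $g_{\mu+\nu}\simeq g_\mu$ for real $\nu$ with $|\nu|_\mu\le c$.
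\end{lem}
\begin{proof}
For $w\notin U$ we have $1+|a_j-a_k|\le3\delta^{-2}|w-a_j||w-a_k|$. With $D=|w-A_\mu|^{1/2}$ this gives $\|D^{-1}A_\nu D^{-1}\|\le1/2$, and so $\|D(w-A_{\mu+\nu})^{-1}D\|\le2$. Also $\jb{a_j-b}\lesssim_\delta(1+|w-b|)|w-a_j|$. The estimate follows from Cauchy's formula on $\partial U$, which has bounded length.

For the last assertion take $h(w)=\jb{w-b}^{-1}$ and $\sigma=1/2$. This gives $\|\jb{A_{\mu+\nu}-b}^{-1/2}\jb{A_\mu-b}^{1/2}\|\lesssim1$. Since
\[
|\nu'|_\mu\simeq\sup_{b\in\RR}\|\jb{A_\mu-b}^{-1/2}A_{\nu'}\jb{A_\mu-b}^{-1/2}\|,
\]
we get $g_{\mu+\nu}\lesssim g_\mu$. In particular $|\nu|_{\mu+\nu}$ is small, and the two points can be interchanged.
\end{proof}

\section{Regularisation of the Jacobian}\label{s:reg}

For a small $c_*>0$, call $\mu$ \emph{nonresonant} if all $a_j$ are at distance at least $c_*$ from $\pi\ZZ\setminus\{0\}$. If $c_*$ is small enough then, for every $\mu$ and $s_0>0$, the point $s\mu$ is nonresonant for at least half of the $s\in[s_0,2s_0]$.

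Call $\mu$ \emph{$M$-separated} if each gap $a_{j+1}-a_j$ is either at least $M$ at $\mu$, or at most $1/M$ on the whole real ball $\{\mu+\nu:|\nu|_\mu\le1\}$. The large gaps then cut the spectrum into clusters. We number these in increasing order by $l=1,2,\dots$ and denote their spectral projections by $P_l$.

\begin{lem}\label{lem:sep}
Let $M$ be large enough, depending on $c_*$. Let $\mu$ be nonresonant and $M$-separated, and let $|\xi|\le1$ with $|P_l\xi|\ge c_*$ for all $l$. Put $x=S_\mu\xi$ and $T=\jb\mu$. Then $\|F_\mu\|\lesssim T$, $|(\partial_\nu F_\mu)x|^2\lesssim g_{\mu,x}(\nu)$, and
\[
|\det S_\mu|\,\big|\det\big(H(x,\mu)+iT^{-1}g_{\mu,x}\big)\big|\lesssim\cM(\mu).
\]
\end{lem}
\begin{proof}
Write $\|\nu\|^2=g_{\mu,x}(\nu)$ and $k(w)=\cot w-1/w$, so that $F^s=s^{-1}+k(sA)A$. By Lemma \ref{lem:fc}, $k(sA_{\mu+\nu})$ is bounded on the complex domain $|s-1|\le c/T$, $\|\nu\|\le c$. Since $|A_\mu x|\le1$, on this domain
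\begin{equation}\label{eq:bdd}
|A_{\mu+\nu}x'|+|F^s_{\mu+\nu}x'|\lesssim1\qquad\text{whenever }|x'-x|\lesssim1/T .
\end{equation}
The first two assertions follow, the second by Cauchy's estimates. Put $\eta(\nu)=F_{\mu+\nu}x$ and $\mathcal P(\nu)=|\partial_\nu\eta|^2+|A_\nu x|^2$. Derivatives are taken at $\nu=0$, in real directions.

\emph{Step 1: there is a real vector $y$ with $|y|\lesssim1$ and}
\begin{equation}\label{eq:y}
y\cdot\partial_\nu^2\eta\ge\tfrac12\|\nu\|^2-C\mathcal P(\nu).
\end{equation}
In this step $o(\cdot)$ refers to $M\to\infty$ and is uniform, and all other constants are independent of $M$. For complex $|\nu|_\mu\le c$ let $P_l(\nu)$ be the Riesz projection of $A_{\mu+\nu}$ that continues $P_l$. Let $n_l$ be its rank and $m_l(\nu)=n_l^{-1}\tr(A_{\mu+\nu}P_l(\nu))$. Lemma \ref{lem:fc} with $b=m_l(0)$ and $\sigma=1/2$ gives $\|P_{l'}P_l(\nu)\|\lesssim M^{-1/2}$ for $l'\ne l$. Hence
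\[
P_l(\nu)-P_l=\sum_{l'\ne l}\big(P_{l'}P_l(\nu)-P_lP_{l'}(\nu)\big)=o(1).
\]
The holomorphic functions
\[
(A_{\mu+\nu}-m_l(\nu))P_l(\nu),\qquad k(A_{\mu+\nu})-\sum_lk(m_l(\nu))P_l
\]
are bounded by Lemma \ref{lem:fc}. For real $\nu$ they are $o(1)$, since the clusters have width at most $d_1/M$. By interpolation between $C^0$ and $C^3$ on the real ball, their first and second derivatives at $0$ are $o(|\nu|_\mu)$ and $o(|\nu|_\mu^2)$. From the first function and $P_l(\partial_\nu P_l)P_l=0$ we obtain
\begin{equation}\label{eq:diag}
P_lA_\nu P_l=(\partial_\nu m_l)P_l+o(\|\nu\|).
\end{equation}
Insert the second in $\eta(\nu)=x+k(A_{\mu+\nu})(A_\mu x+A_\nu x)$. With $e_l=k'(m_l(0))\sin(A_\mu)P_l\xi$, this gives
\begin{align}
P_l\partial_\nu\eta&=(\partial_\nu m_l)e_l+O(|A_\nu x|)+o(\|\nu\|),\label{eq:d1}\\
P_l\partial^2_\nu\eta&=(\partial^2_\nu m_l)e_l+O(|\partial_\nu m_l|^2+|A_\nu x|^2)+o(\|\nu\|^2).\label{eq:d2}
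\end{align}
If a cluster is symmetric about $0$, then $m_l\equiv0$. Every other cluster is at distance at least $M/2$ from $0$. For these $|e_l|\simeq1$, because $k'(w)=w^{-2}-\sin^{-2}w$. So \eqref{eq:d1} yields, for all $l$,
\begin{equation}\label{eq:dm}
|\partial_\nu m_l|^2\lesssim\mathcal P(\nu)+o(\|\nu\|^2).
\end{equation}
Let $\Psi=\sum_ll\,n_lm_l$, and let $l(j)$ be the cluster of $a_j$. Second-order perturbation theory gives
\begin{equation}\label{eq:Psi}
\partial_\nu^2\Psi=2\sum_{l(j)>l(j')}(l(j)-l(j'))\frac{|(A_\nu)_{jj'}|^2}{a_j-a_{j'}} .
\end{equation}
This dominates the terms of $g_\mu$ that link different clusters. The other terms are controlled by \eqref{eq:diag} and \eqref{eq:dm}. Therefore $\|\nu\|^2\le\partial_\nu^2\Psi+C\mathcal P(\nu)+o(\|\nu\|^2)$. Take $y=\Re\sum l\,n_le_l/|e_l|^2$, summed over the clusters that are not symmetric about $0$. As $\partial_\nu^2\eta$ is real, \eqref{eq:d2} and \eqref{eq:dm} give $y\cdot\partial_\nu^2\eta=\partial_\nu^2\Psi+O(\mathcal P(\nu))+o(\|\nu\|^2)$. This proves \eqref{eq:y}.

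\emph{Step 2: monotonicity.} For a small constant $\kappa>0$ put
\[
x_s=x+(s-1)(\eta(0)-\kappa y),\qquad H(s)=H^s(x_s,\mu).
\]
By \eqref{eq:ds} and $A^T=-A$, with $\eta_s=F^s_{\mu+\nu}x_s$,
\[
\frac{d}{ds}\phi^s(x_s,\mu+\nu)=-\tfrac12\eta_s\cdot\eta_s+\tfrac12A_{\mu+\nu}x_s\cdot A_{\mu+\nu}x_s+\eta_s\cdot(\eta(0)-\kappa y).
\]
This is bounded on the domain of \eqref{eq:bdd}. So $H'(s)=O(g_{\mu,x})$ and $H''(s)=O(Tg_{\mu,x})$ for $|s-1|\le c/(2T)$. Differentiating twice in $\nu$ at $s=1$, and recalling that $A_\nu x$ is purely imaginary, we find
\[
-H'(1)\nu\cdot\nu=\mathcal P(\nu)+\kappa\,y\cdot\partial_\nu^2\eta\ge\tfrac\kappa2\|\nu\|^2 .
\]
Take $s=1-i\kappa'/T$ with $\kappa'$ a sufficiently small constant. Then $H(s)-H(1)=O(g_{\mu,x}/T)$ and $\Im H(s)\gtrsim g_{\mu,x}/T$. By Lemma \ref{lem:lin}, $|\det(H(1)+ig_{\mu,x}/T)|\lesssim|\det H(s)|$. By nonresonance, the eigenvalues of both $S_\mu$ and $S^s_\mu$ have moduli $\simeq\jb{a_j}^{-1}$. Hence $\xi_s=(S_\mu^s)^{-1}x_s$ is bounded, and
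\[
|\det S_\mu||\det H(s)|\simeq|\cJ(s,\xi_s,\mu)|\lesssim\cM(\mu)
\]
by \eqref{eq:J} and \eqref{eq:Mcx}.
\end{proof}

For $\lambda\ge1$, the \emph{regularised Jacobian} $\cJ^\sharp(s,\xi,\mu)$ is the determinant of the linear map
\[
(d\xi,d\mu)\mapsto\big(dx+i\lambda^{-1}d\eta,\ du+i\lambda^{-1}g_{\mu,x}\,d\mu\big).
\]
It is a polynomial of bounded degree in $\xi$ and an exponential polynomial of bounded order in $s$.

\begin{prp}\label{prp:reg}
Let $\jb{\mu_0}\lesssim\lambda$. Let $\cQ\subset\{|\mu-\mu_0|_{\mu_0}\le c\}$ be a cube for $g_{\mu_0}$ of sufficiently small side $\rho$. Then, for at least half of the $\mu\in\cQ$,
\[
\sup_{|\xi|\le1}|\cJ^\sharp(1,\xi,\mu)|\lesssim\rho^{-C}\cM(\mu).
\]
The exponent $C$ depends only on $G$.
\end{prp}
\begin{proof}
The sets $\{a_{j+1}-a_j\le\rho^{8n}\}$, $0\le n\le d_1$, are tame. By (F3), the points within $g_{\mu_0}$-distance $\rho^2$ of their boundaries fill a fraction $O(\rho)$ of $\cQ$. Let $\mu\in\cQ$ be any other point. There are $d_1-1$ gaps, so for some $n<d_1$ no gap at $\mu$ lies in $(\rho^{8n+8},\rho^{8n}]$.

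Let $s_0=\rho^{-8n-6}$ and $s\in[s_0,2s_0]$. By \eqref{eq:g}, the unit ball at $s\mu$ consists of points $s(\mu+\nu)$ with $|\nu|_\mu\le s^{-1/2}\le\rho^3$. So each gap is at least $\rho^{-6}$ at $s\mu$, or at most $2\rho^2$ on that ball. Thus $s\mu$ is $M$-separated, with projections $P_l$ independent of $s$. For small $c_*$, Lemma \ref{lem:sep} applies to $(\xi,s\mu)$ on the product of at least half of the unit ball and at least half of $[s_0,2s_0]$.

Let $Z\nu=(\partial_\nu F^s_\mu)x$. By \eqref{eq:gen}, $d\eta=F^sdx+Zd\mu$ and $du=-Z^Tdx-H^sd\mu$. Taking a Schur complement,
\[
\cJ^\sharp=\det S^s\,\det\Big(I+\frac i\lambda F^s\Big)\det\Big(-H^s+\frac i\lambda g_{\mu,x}+\frac i\lambda Z^T\Big(I+\frac i\lambda F^s\Big)^{-1}Z\Big).
\]
Mark by primes the quantities at time $1$ attached to $\xi$ and $\mu'=s\mu$. Then
\[
S^s=sS',\quad F^s=F'/s,\quad Z=sZ',\quad H^s=s^3H',\quad g_{\mu,x}\le s^2g_{\mu',x'},\quad \lambda^{-1}\lesssim s/\jb{\mu'} .
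\]
On the product set just described, Lemmas \ref{lem:lin} and \ref{lem:sep} and \eqref{eq:Mdil} therefore give $|\cJ^\sharp|\lesssim s^{d_1+3d_2}\cM(s\mu)\lesssim\rho^{-C}\cM(\mu)$. By (F1) and (F2) this extends to all $|\xi|\le1$ and $s\in[0,2s_0]$.
\end{proof}

\section{Oscillatory integrals with polynomial phase}\label{s:osc}

Let $\Pi=[-1,1]^n$ and $\mathcal U=\{\theta\in\CC^n:|\Re\theta_j|\le3,\ |\Im\theta_j|\le1\}$. The constant in the next lemma does not depend on the coefficients of the phase.

\begin{lem}\label{lem:ns}
Let $P$ be a real polynomial of degree at most $D$ with $|\nabla P|\ge K\ge4$ on $\mathcal U$. If $q$ is smooth and supported in $\Pi$, then $|\int e^{iP}q|\lesssim_{n,D,N}K^{-N}\|q\|_{C^{2N+1}}$ for all $N$.
\end{lem}
\begin{proof}
Consider the compact tame sets
\begin{align*}
X&=\{\theta\in\mathcal U:|\Im\theta|\le K^{-1/2},\ \Im P\ge0\},\\
Y&=\{\theta\in X:\Im P\ge K^{1/2}\text{ or }\Re\theta\notin\operatorname{int}\Pi\}.
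\end{align*}
Follow the unit-speed gradient flow of $\Im P$ for time $K^{-1/2}$. It moves the real cube $2\Pi$ within $X$ into $Y$, and keeps the boundary of the cube in $Y$. So $[2\Pi]=0$ in $H_n(X,Y;\ZZ)$. Triangulate $X$ compatibly with $Y$ and $2\Pi$ as in (F3). Then $[2\Pi]=\partial\Sigma+\Sigma'$ with simplicial chains $\Sigma$ in $X$ and $\Sigma'$ in $Y$. Only finitely many combinatorial types occur, so the coefficients can be taken bounded. By (F3), both chains then have bounded mass.

Let $\tilde q(\theta)=\sum_{|\beta|\le2N}\partial^\beta q(\Re\theta)(i\Im\theta)^\beta/\beta!$. On $X$ we have $|\bar\partial\tilde q|\lesssim K^{-N}\|q\|_{C^{2N+1}}$. Stokes' formula gives
\[
\int e^{iP}q=\int_\Sigma e^{iP}\,\bar\partial\tilde q\wedge d\theta+\int_{\Sigma'}e^{iP}\tilde q\,d\theta .
\]
Here $|e^{iP}|\le1$ on $X$, and at each point of $Y$ either $|e^{iP}|\le e^{-\sqrt K}$ or $\tilde q=0$.
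\end{proof}

For $m=m(r,\theta)$ on $\RR\times\RR^n$, with $r$ confined to a fixed compact subset of $\RR^+$, put
\[
\cI[m](t,y)=\iint e^{ir(y\cdot\theta-t)}m(r,\theta)\,dr\,d\theta,\qquad\|m\|_A=\|\cI[m]\|_{L^1(\RR^{1+n})}.
\]
This norm is unchanged by invertible affine changes of $\theta$, and by multiplication by $e^{irl(\theta)}$ with $l$ real affine. A \emph{bump} is a function with fixed compact support and uniformly bounded derivatives of each order.

\begin{prp}\label{prp:poly}
Let $P$ be a real polynomial of degree at most $D$, and let $q$ be a bump supported where $\theta\in\Pi$. Let $\Delta\ge1$ bound all minors of $\nabla^2P$ on $\Pi$. Then $\|e^{irP}q\|_A\lesssim_{D,\epsilon}\Delta^{1/2+\epsilon}$ for all $\epsilon>0$. If $D=2$, this holds with $\epsilon=0$.
\end{prp}
\begin{proof}
Write $\cI=\cI[e^{irP}q]$. By Plancherel's theorem $\|\cI\|_2\lesssim1$. For $K\ge1$, let $E_K$ be the set of real $(t,y)$ for which there are $\theta\in\mathcal U$, $w\in\CC^n$ and $w_0\in\CC$ with $|w|,|w_0|\le1$ and
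\begin{equation}\label{eq:EK}
y=-\nabla P(\theta)+Kw,\qquad t=y\cdot\theta+P(\theta)+Kw_0 .
\end{equation}
Split the $r$-support into short intervals and apply Lemma \ref{lem:ns} in the variables $(r,\theta)$. This gives $|\cI|\lesssim K^{-N}$ outside $E_K$.

Choose a tame selection $\sigma:(t,y)\mapsto(\theta,w,w_0)$ on $E_K$. It is injective, it is $C^1$ off a null set, and its image has bounded $(n+1)$-volume by (F3). By \eqref{eq:EK}, $dt=\theta\cdot dy+Kw\cdot d\theta+Kdw_0$. So $dt\wedge dy$ is the pullback under $\sigma$ of
\[
K(dw_0+w\cdot d\theta)\wedge\bigwedge_j\Big(Kdw_j-\sum_k\partial_j\partial_kP(\theta)\,d\theta_k\Big).
\]
The minors are polynomials of bounded degree, hence $O(\Delta)$ on $\mathcal U$. It follows that $|E_K|\lesssim K^{n+1}\Delta$, and
\[
\|\cI\|_1\lesssim|E_K|^{1/2}+\sum_{j\ge0}(2^jK)^{-N}|E_{2^{j+1}K}|\lesssim K^{(n+1)/2}\Delta^{1/2}+K^{n+1-N}\Delta .
\]
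Take $K$ a small power of $\Delta$, and $N$ large.

If $D=2$, we may assume $P=\frac12\sum h_j\theta_j^2$. Absorb the terms with $|h_j|\le1$ into $q$. For each of the other variables,
\[
\int e^{ir(y_j\theta_j+h_j\theta_j^2/2)}q\,d\theta_j=c_\pm|rh_j|^{-1/2}e^{-iry_j^2/(2h_j)}\big(e^{i\partial_j^2/(2rh_j)}q\big)\big|_{\theta_j=-y_j/h_j},
\]
and the operator on the right preserves Schwartz bounds uniformly. So $|\cI|$ is $\prod|h_j|^{-1/2}$ times a uniformly rapidly decreasing function of $t+\sum y_j^2/(2h_j)$, the $y_j/h_j$, and the remaining components of $y$. Here sums and products run over $|h_j|>1$. Integration gives $\prod|h_j|^{1/2}\lesssim\Delta^{1/2}$.
\end{proof}

\section{A representation of the wave kernel}\label{s:rep}

\subsection{Subordination}\label{ss:sub}

Let $\lambda$ be large and $\beta\in C_c^\infty(\RR^+)$. Let $z=1-i\varepsilon_0/\lambda$, with a small constant $\varepsilon_0>0$. Denote by $\cK_\psi(t,\cdot)$ the convolution kernel of
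\[
\lambda\int\beta(r)\,e^{-i\lambda rt}\exp\Big(-\frac{iz\opL}{2\lambda r}\Big)\psi\Big(\frac{D_u}{\lambda r}\Big)\,dr .
\]
The Mehler formula \cite[Proposition 4]{MM0}, continued to complex time, gives
\begin{equation}\label{eq:K}
\cK_\psi(t,x,u)=c\lambda^{1+Q/2}\iint e^{i\lambda r(\mu\cdot u+\phi^z(x,\mu)-t)}\,\frac{r^{Q/2}\beta(r)\psi(\mu)}{(\det S^z_\mu)^{1/2}}\,d\mu\,dr .
\end{equation}

Let $t$ range over a compact interval $I\subset\RR^+$. For $\psi=1$ the operator is $M_t(\sqrt\opL/\lambda)$, where
\[
M_t(\ell)=\lambda\int\beta(r)e^{-\varepsilon_0\ell^2/(2r)}e^{-i\lambda(rt+\ell^2/(2r))}\,dr .
\]
The phase has the single nondegenerate critical point $r=\ell/\sqrt{2t}$. Away from $\sqrt{2t}\supp\beta$, the function $M_t$ is $O(\lambda^{-N})$ in every Schwartz seminorm. On compact subsets of $\RR^+$, stationary phase gives, with all derivatives,
\[
\lambda^{-1/2}e^{i\lambda\sqrt{2t}\,\ell}M_t(\ell)=c(t,\ell)\beta(\ell/\sqrt{2t})+O(\lambda^{-1}),\qquad c(t,\ell)\ne0 .
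\]
Also $e^{-i\sqrt{2t\opL}}\chi(\sqrt{2t\opL}/\lambda)$ is conjugate to $W_\lambda$ by a dilation. We draw two consequences, using (F5).

First, if $\chi$ does not vanish on $2I\cdot\supp\beta$, then
\begin{equation}\label{eq:sublow}
\|\cK_1\|_{L^1(I\times G)}\lesssim\lambda^{1/2}\|W_\lambda\|_{1\to1}+1 .
\end{equation}

Second, let $\sum_T\psi_T=1$, $T=1,2,4,\dots$, be a dyadic partition of unity with $\jb\mu\simeq T$ on $\supp\psi_T$. Put $W_{\lambda,T}=W_\lambda\psi_T(D_u/\lambda)$. This vanishes unless $T\lesssim\lambda$, since $|D_u|\lesssim\opL$ spectrally \cite[Remark 4.2]{MM1}. Take $I=[1/4,1]$ and $\beta=1$ near $(2I)^{-1}\supp\chi$. Choose a dyadic cutoff $\tilde\psi_T$ with $\tilde\psi_T(\mu)=1$ whenever $2tr\mu\in\supp\psi_T$ for some $t\in I$, $r\in\supp\beta$. Then the dilate of $W_{\lambda,T}$ is $\lambda^{-1/2}$ times convolution by $\cK_{\tilde\psi_T}(t)$, followed by a uniformly $L^1$-bounded operator. Averaging in $t$,
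\begin{equation}\label{eq:subup}
\|W_{\lambda,T}f\|_1\lesssim\lambda^{-1/2}\int_I\|f_t*\cK_{\tilde\psi_T}(t)\|_1\,dt,
\end{equation}
where $f_t$ is the $L^1$-normalised dilate of $f$ by the factor $\sqrt{2t}$.

\subsection{A normal form across caustics}

By Lemma \ref{lem:fc} the metric $g$ is slowly varying. So, for a small constant $c_1$, we can write $\tilde\psi_T$ as a sum of bumps $\psi$ adapted to balls $\mathcal B=\{|\mu-\mu_0|_{\mu_0}\le c_1\}$ whose doubles overlap boundedly \cite[\S1.4]{Ho}. By \eqref{eq:g} there are $O(T^{d_2})$ balls, and $\jb\mu\simeq T$ on their doubles. Fix one, and write $\mu=\mu_0+\Gamma v$, where $\Gamma$ is linear and $|\Gamma v|_{\mu_0}=|v|$.

\begin{prp}\label{prp:nf}
There are real symmetric matrices $C_\mu$, affine in $\mu$, with the following properties on $2\mathcal B$. The matrices $\Xi=\cos A_\mu-C_\mu S_\mu$, $\Xi^{-1}$ and $R=S_\mu\Xi^{-1}$ are bounded with all their $v$-derivatives. With $\theta=(\zeta,v)\in\RR^d$ and $\omega(\theta)=\frac12R\zeta\cdot\zeta$,
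\begin{equation}\label{eq:nf}
\cK_\psi(t,x,u)=\lambda^{d+1}|\det\Gamma|\;\cI[e^{-i\lambda r\omega}q](\lambda t',\lambda y').
\end{equation}
Here $q(r,\theta)$ has uniform Schwartz bounds and is supported in $r\in\supp\beta$, $|v|\le c_1$, and
\[
t'=t-\mu_0\cdot u-\tfrac12C_{\mu_0}x\cdot x,\qquad y'=\big(x,\ \Gamma^T(u+\tfrac12\nabla_\mu(C_\mu x\cdot x))\big).
\]
In particular $\|\cK_\psi\|_{L^1(\RR\times G)}=\|e^{-i\lambda r\omega}q\|_A$. Moreover, at $\zeta=\Xi\xi$,
\begin{align}
|\det\nabla^2\omega|&\simeq(\det\Gamma)^2|\cJ(1,\xi,\mu)|,\label{eq:h1}\\
|\det(\nabla^2\omega+i\lambda^{-1}I)|&\lesssim(\det\Gamma)^2|\cJ^\sharp(1,\xi,\mu)|\qquad\text{if }|\xi|\le1.\label{eq:h2}
\end{align}
\end{prp}
\begin{proof}
Write $A_0=A_{\mu_0}$ and $B=\jb{A_0}$, and let $\dot B_\nu$ be the derivative $\partial_\nu\jb{A_\mu}$ at $\mu_0$. In an eigenbasis of $A_0$, the entries of $\dot B_\nu$ are $(A_\nu)_{jk}(a_j+a_k)/(\jb{a_j}+\jb{a_k})$. So those of $D_\nu=\dot B_\nu-A_0B^{-1}A_\nu$ are at most $2|(A_\nu)_{jk}|\jb{a_k}/(\jb{a_j}+\jb{a_k})$ in modulus. Hence $\|D_\nu B^{-1/2}\|\lesssim|\nu|_{\mu_0}$. For an integer $\kappa\in[0,d_1]$ set
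\[
C_\mu=\kappa(B+\dot B_{\mu-\mu_0})=\kappa(A_0B^{-1}A_\mu+B^{-1}+D_{\mu-\mu_0}).
\]
By Lemma \ref{lem:fc}, the matrices $\cos(sA_\mu)$, $\sin(sA_\mu)$ and $B^{1/2}S^s_\mu$ are bounded for complex $|v|\le c$, $|s-1|\le1/T$. Hence so is $\Xi^s=\cos(sA_\mu)-C_\mu S^s_\mu$. The same bounds give, on $2\mathcal B$,
\begin{equation}\label{eq:C}
\|C_\mu\|\lesssim T,\qquad|(\partial_\nu C)x|^2\lesssim g_{\mu,x}(\nu)\quad\text{for }x=S_\mu\xi,\ |\xi|\le1 .
\end{equation}

At $v=0$, $s=1$, the eigenvalues of $\Xi^s$ are $\cos a_j-\kappa\jb{a_j}\sin(a_j)/a_j$. The vector $(\cos a,\jb a\sin(a)/a)$ has length at least $1$. So, for each $j$, at most one value of $\kappa$ makes the eigenvalue smaller in modulus than a certain constant. Choose $\kappa$ avoiding these values. By Cauchy's estimates, $(\Xi^s)^{-1}$ and $R^s=S^s_\mu(\Xi^s)^{-1}$ are holomorphic and bounded for $|v|\le c'$, $|s-1|\le c'/T$. We take $c_1$ much smaller than $c'$.

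Where $S^s_\mu$ is invertible, $R^s=(F^s_\mu-C_\mu)^{-1}$. So $R^s$ is symmetric, and $\partial_sR^s=(\Xi^s)^{-T}(\Xi^s)^{-1}$ by \eqref{eq:ds}. Since $T\lesssim\lambda$, for small $\varepsilon_0$ the matrix $i\lambda(R^z-R)$ is bounded with all its $v$-derivatives, and its real part is $\gtrsim I$ for real $v$. The Gaussian integral gives
\[
\frac{e^{i\lambda r\phi^z}}{(\det S^z_\mu)^{1/2}}=c\,\frac{(\lambda r)^{d_1/2}}{(\det\Xi^z)^{1/2}}\int e^{i\lambda r(x\cdot\zeta+C_\mu x\cdot x/2-R^z\zeta\cdot\zeta/2)}\,d\zeta .
\]
Inserting this in \eqref{eq:K} proves \eqref{eq:nf}, with
\[
q=c\,r^d\beta(r)\psi(\mu)(\det\Xi^z)^{-1/2}e^{-i\lambda r(R^z-R)\zeta\cdot\zeta/2}.
\]

For the Hessian we use the variables $(\zeta,\mu)$; passing to $v$ produces the factor $(\det\Gamma)^2$. At $\zeta=\Xi\xi=\eta-C_\mu x$, formula \eqref{eq:gen} gives $\nabla\omega=(x,u+\frac12\nabla_\mu(C_\mu x\cdot x))$. Let $Y\nu=(\partial_\nu C)x$ and $L=\left(\begin{smallmatrix}I&Y\\0&I\end{smallmatrix}\right)$. Then
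\[
\nabla^2\omega\,(d\zeta,d\mu)=L^T(dx,du),\qquad L(d\zeta,d\mu)=(d\eta-C_\mu dx,\ d\mu).
\]
The first identity gives \eqref{eq:h1}. Put $E=(I+iC_\mu/\lambda)^{-1}$. Combining the two identities,
\[
\Big(\nabla^2\omega+\frac i\lambda L^T(E\oplus g_{\mu,x})L\Big)(d\zeta,d\mu)=L^T\Big(E\big(dx+\tfrac i\lambda d\eta\big),\ du+\tfrac i\lambda g_{\mu,x}d\mu\Big).
\]
So the matrix on the left has determinant $O(|\cJ^\sharp|)$. We have $\|E\|\le1$, and \eqref{eq:C} gives $\Re E\gtrsim I$ and $L^T(I\oplus g_{\mu,x})L\gtrsim I\oplus g_{\mu_0}$. Now \eqref{eq:h2} follows from Lemma \ref{lem:lin}, applied twice with the form $\lambda^{-1}L^T(I\oplus g_{\mu,x})L$.
\end{proof}

\section{$L^1$-estimates from above}\label{s:upper}

In this section the constants depend on $\chi$ only through its support and finitely many of its derivatives.

\begin{prp}\label{prp:up}
For all $\epsilon>0$, $\|W_{\lambda,T}\|_{1\to1}\lesssim_\epsilon\lambda^{(d-1)/2}T^{\alpha+\epsilon}$.
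\end{prp}
\begin{proof}
We claim that, for each ball $\mathcal B$,
\begin{align}
\|\cK_\psi\|_1&\lesssim\lambda^{d/2}\Big(\int_{2\mathcal B}\cM^{1/2}\,d\mu+\lambda^{-1/6}\Big),\label{eq:u1}\\
\|\cK_\psi\|_1&\lesssim_\epsilon\lambda^{d/2+\epsilon}\int_{2\mathcal B}\cM^{1/2}\,d\mu.\label{eq:u2}
\end{align}
Use \eqref{eq:u1} if $\lambda\ge T^{6(d_2+|\alpha|)}$ and \eqref{eq:u2} otherwise. Summing over the balls then gives the result, by \eqref{eq:subup} and Proposition \ref{prp:V}.

To prove the claim, split $q$ into pieces on which $\zeta$ lies in a unit cube. The constants below grow polynomially with the centre of this cube, while the pieces decay faster than any power. So we may treat $q$ as a bump.

For \eqref{eq:u1}, split $\theta$ into cubes of side $\lambda^{-1/3}$ and rescale them to unit size. The cubic Taylor remainder of $\lambda\omega$ can then be absorbed into the bump. By the quadratic case of Proposition \ref{prp:poly}, each cube contributes
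\[
\lesssim\lambda^{d/6}\big(|\det\nabla^2\omega(\theta)|^{1/2}+\lambda^{-1/6}\big)
\]
for any of its points $\theta$. The cubes have volume $\lambda^{-d/3}$, and $d\mu=|\det\Gamma|\,dv$. So \eqref{eq:u1} follows from \eqref{eq:h1}.

For \eqref{eq:u2}, let $\rho=\lambda^{-\delta}$ with $\delta>0$ small. Split only $v$, into boundedly overlapping cubes $\cQ$ of side $\rho$, and rescale them to unit size. Replace $R$ by its Taylor polynomial of degree $\lceil1/\delta\rceil$ at the centre. In the rescaled variables, $-\lambda\omega$ becomes a real polynomial $P$ plus an error with bounded derivatives, which we absorb into the bump. The rescaling only decreases the minors of the Hessian. So, by Lemma \ref{lem:lin} and \eqref{eq:h2}, for $|\zeta|\le c$ every minor of $\nabla^2P$, including the empty minor $1$, is $\lesssim\lambda^d(\det\Gamma)^2|\cJ^\sharp(1,\Xi^{-1}\zeta,\mu)|$. By Proposition \ref{prp:reg} and Chebyshev's inequality, on at least a quarter of $\cQ$ this is
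\[
\lesssim\rho^{-C}\lambda^d\Big(\int_{\cQ}\cM^{1/2}\,d\mu\Big)^2 .
\]
By (F1), the minors obey this bound on the whole support. They are also $O(\lambda^d)$. By Proposition \ref{prp:poly}, the contribution of $\cQ$ is therefore $\lesssim_\delta\lambda^{d/2+C\delta}\int_\cQ\cM^{1/2}d\mu$, with $C$ independent of $\delta$. Summation gives \eqref{eq:u2}.
\end{proof}

An \emph{atom} of radius $\varrho$ is a function $f$ supported in the sub-Riemannian ball $B(0,\varrho)$, with $\int f=0$ and $\|f\|_2\le\varrho^{-Q/2}$.

\begin{prp}\label{prp:atom}
Let $f$ be an atom of radius $\varrho$ and $\ell=\min\{\varrho,1\}$. If $\lambda\ell\ge1$, then $\|W_{\lambda,T}f\|_1\lesssim\lambda^{(d-1)/2}T^C(\lambda\ell)^{-1/4}$.
\end{prp}
\begin{proof}
We use an exceptional set as in \cite{SSS}. Let $1\le Z\le\lambda\ell$. For each ball, let $E$ be the set where
\begin{equation}\label{eq:exc}
|y'-\nabla\omega(\theta)|\le\ell^{1/2},\qquad|t'-y'\cdot\theta+\omega(\theta)|\le\ell
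\end{equation}
for some $\theta$ with $|\zeta|\le Z$, $|v|\le2c_1$. Split $\theta$ into cubes of side $\lambda^{-1/2}$ with centres $\theta_j$, and linearise $\omega$ on each. By \eqref{eq:nf}, each piece of $\cK_\psi$ is $O(\jb{\theta_j}^{-N})$ times an $L^1$-normalised Schwartz function of $\lambda^{1/2}(y'-\nabla\omega(\theta_j))$ and $\lambda(t'-y'\cdot\theta_j+\omega(\theta_j))$. Hence $\|\cK_\psi\|_{L^1(E^c)}\lesssim_N\lambda^{d/2}Z^{-N}$.

Moving $\theta$ to a point of an $\ell^{1/2}$-net preserves \eqref{eq:exc} up to a factor $O(Z^C)$. So, in the variables $(t',y')$, the $K\ell$-neighbourhood of $E$ has measure $\lesssim(KZ)^C\ell$ for $K\geq1$. On the relevant region, the change of variables and its inverse have Lipschitz constants $O((TZ)^C)$. Let $E^*\subset I\times G$ be obtained by multiplying the time slices of all the sets $E$ on the left by $B(0,2\varrho)$. Then $|E^*|\lesssim(TZ)^C\varrho$ if $\varrho\le1$, and $|E^*|\lesssim(TZ)^C\varrho^Q$ otherwise. Outside $E^*$, the function $f_t*\cK_{\tilde\psi_T}(t)$ has $L^1$-norm $\lesssim T^C\lambda^{d/2}Z^{-N}$.

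By van der Corput's lemma in $r$, the joint spectral multiplier with kernel $\cK_{\tilde\psi_T}(t)$ is $O(\lambda^{1/2})$. It is supported where $|D_u|\lesssim\lambda T$. Since $\|f\|_{L^2_xL^1_u}\lesssim\varrho^{-d_1/2}$,
\[
\|f_t*\cK_{\tilde\psi_T}(t)\|_2\lesssim\lambda^{1/2}\min\{(\lambda T)^{d_2/2}\varrho^{-d_1/2},\ \varrho^{-Q/2}\}.
\]
As $d_1\ge2$, the Cauchy--Schwarz inequality bounds the $L^1$-norm on $E^*$ by a constant times $(TZ)^C\lambda^{d/2}(\lambda\ell)^{-1/2}$. Take $Z$ a small power of $\lambda\ell$ and apply \eqref{eq:subup}.
\end{proof}

\section{$L^1$-estimates from below}

\begin{prp}\label{prp:low}
There is $c>0$ such that, if $\chi\ne0$ and $\lambda$ is large, then $\|W_\lambda\|_{1\to1}\gtrsim\lambda^{(d-1)/2}V(\lambda^c)$.
\end{prp}
\begin{proof}
Let $T=\lambda^c$. The exponents $C$ below do not depend on $c$. Choose a short interval $I$ around $1/2$ and $\beta\neq0$ so that \eqref{eq:sublow} holds. Let $\cK$ be obtained from $\cK_1$ by a smooth cutoff in $D_u/(\lambda T)$ that equals $1$ on the part $|\mu|\le2T$ of \eqref{eq:K}. Then $\cK$ also satisfies \eqref{eq:sublow}. For real $a$,
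\[
\Im(a\cot za)=\frac{a\sinh(2\varepsilon_0a/\lambda)}{2|\sin za|^2}\ge\frac{\varepsilon_0}\lambda\Big|\frac a{\sin za}\Big|^2 .
\]
So $\int|e^{i\lambda r\phi^z}|^2dx\lesssim|\det S^z_\mu|$, and Plancherel's theorem in $(t,u)$ gives
\begin{equation}\label{eq:L2}
\|\cK\|_{L^2(\RR\times G)}\lesssim T^C\lambda^{(d+1)/2}.
\end{equation}

Let $I'$ be the middle third of $I$. For a large constant $n$ put
\[
\Omega_x=\{|\mu|\le T:\ |\det S_\mu|\ge T^{-n},\ |\det H(x,\mu)|\ge T^{-n},\ \tfrac12|S_\mu^{-1}x|^2\in I'\}.
\]
This set is empty unless $|x|\le2$. We claim that
\begin{equation}\label{eq:mass}
\int\!\!\int_{\Omega_x}|\det H/\det S_\mu|^{1/2}\,d\mu\,dx\gtrsim V(T).
\end{equation}
The substitution $x=S_\mu\xi$ turns the integrand into $|\cJ(1,\xi,\mu)|^{1/2}$, which is bounded and homogeneous in $\xi$. So the last condition in $\Omega_x$ costs a constant factor. Where $|\det H|<T^{-n}$, the integrand is at most $T^{-n/2}$. Where $|\det S_\mu|<T^{-n}$, some $a_j$ is within $O(T^{1-n/d_1})$ of $\pi\ZZ\setminus\{0\}$, and this happens on a fraction $O(T^{1-n/d_1})$ of each ray. For large $n$ both omitted parts tend to $0$ as $T\to\infty$. This proves \eqref{eq:mass}.

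Fix $x$. Take a grid of side $\rho=T^{-n'}$, with $n'$ much larger than $n$, and consider the cubes $\cQ$ that meet $\Omega_x$. Let $S_\cQ$ and $H_\cQ$ be the values of $S_\mu$ and $H$ at the centre. On $5\cQ$ the matrices $S_\cQ^{-1}S_\mu$ and $H_\cQ^{-1}H$ are close to $I$. There the norms of $S_\mu^{-1}$, $H^{-1}$ and each derivative of $\phi$ are $O(T^C)$. By \eqref{eq:ds}, the factor $e^{i\lambda r(\phi^z-\phi)}$ has modulus $\simeq1$, bounded $r$-derivatives, and $\mu$-derivatives $O(T^C)$. We keep a subfamily for which the cubes $5\cQ$ are $\rho$-separated and which carries a fixed fraction of the inner integral in \eqref{eq:mass}.

Let $\psi_\cQ\ge0$ be a bump adapted to $2\cQ$ and equal to $1$ on $\cQ$. Put
\[
h_\cQ(t,u)=\lambda^{-1-d/2}|\det H_\cQ\det S_\cQ|^{1/2}\,\cK_{\psi_\cQ}(t,x,u).
\]
By \eqref{eq:K} and Plancherel's theorem,
\begin{equation}\label{eq:pair}
\iint\cK\,\overline{h_\cQ}\,dt\,du\simeq\lambda^{d/2}\rho^{d_2}|\det H_\cQ/\det S_\cQ|^{1/2}.
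\end{equation}

The map $-\nabla_\mu\phi$ is a diffeomorphism on $5\cQ$. Let $\mu_\cQ(u)$ be its inverse, $U_\cQ$ the image of $3\cQ$, and $t_\cQ(u)=\mu_\cQ(u)\cdot u+\phi(x,\mu_\cQ(u))$. Then $\nabla t_\cQ=\mu_\cQ$. By \eqref{eq:ds}, $t_\cQ=\frac12|S^{-1}_{\mu_\cQ}x|^2$, which stays well inside $I$. Apply stationary phase in $\mu$ for $u\in U_\cQ$, and integration by parts for $u\notin U_\cQ$ \cite[\S7.7]{Ho}. The constants in the remainders are polynomial in the bounds listed above. We obtain $h_\cQ=h_\cQ^0+e_\cQ$, where
\[
|h^0_\cQ|\lesssim\mathbf 1_{U_\cQ}(u)\,(1+\lambda|t-t_\cQ(u)|)^{-2},\qquad\|e_\cQ\|_2\lesssim T^C\lambda^{-3/2}.
\]
The first bound is uniform in $T$, by the normalisation of $h_\cQ$. The second follows from Plancherel's theorem in $t$.

Let $Y_\cQ=\{u\in U_\cQ,\ |t-t_\cQ(u)|\le\lambda^{-3/4}\}$. Restricting $h_\cQ^0$ to $Y_\cQ$ changes it by $O(T^C\lambda^{-7/8})$ in $L^2$. For $\cQ\ne\cQ'$ we have $|\nabla t_\cQ-\nabla t_{\cQ'}|\ge\rho$ on the $T^{-C}$-neighbourhood of $U_\cQ\cap U_{\cQ'}$. So $|Y_\cQ\cap Y_{\cQ'}|\lesssim T^C\lambda^{-3/2}$. There are $O(T^C)$ cubes. Deleting all the overlaps, we arrive at
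\[
\sum_\cQ h_\cQ=h+e,\qquad|h|\lesssim\mathbf 1_I(t),\qquad\|e\|_2\lesssim T^C\lambda^{-3/4}.
\]
By \eqref{eq:pair}, for each $x$,
\[
\lambda^{d/2}\int_{\Omega_x}\Big|\frac{\det H}{\det S_\mu}\Big|^{1/2}d\mu\lesssim\|\cK(\cdot,x,\cdot)\|_{L^1(I\times\RR^{d_2})}+T^C\lambda^{-3/4}\|\cK(\cdot,x,\cdot)\|_2 .
\]
Integrate over $|x|\le2$ and use \eqref{eq:sublow}, \eqref{eq:L2} and \eqref{eq:mass}:
\[
\lambda^{d/2}V(T)\lesssim\lambda^{1/2}\|W_\lambda\|_{1\to1}+T^C\lambda^{d/2-1/4}.
\]
For small $c$ the last term is negligible.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
The lower bound is Proposition \ref{prp:low}. For the upper bound, sum Proposition \ref{prp:up} over dyadic $T\lesssim\lambda$ and use \eqref{eq:alpha}. If $V$ is bounded, then $\alpha<0$, and the sum is bounded when $\epsilon<|\alpha|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
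By dilation and complex conjugation it suffices to consider $e^{-i\sqrt\opL}$. Bounded $\lambda$ are covered by (F5). Theorem \ref{thm:quant} shows that (W1) holds for $p=1$ and all $s>s_1$ if and only if $\alpha\le0$. It also shows that (W1) holds for $p=1$, $s=s_1$ if and only if $\alpha<0$. Interpolation with $p=2$ and duality give the other $p$. For $s>s_p$, (W2) follows by a dyadic decomposition of the symbol and (F5). For any $s$, (W3) follows from (W2) with $a=\jb\cdot^{-s}$ and $b=\jb\cdot^{1-s}$. This proves (i) and (ii).

For (iii), let $a\in S^{-(d-1)/2}$. Up to an $L^1$-bounded operator, $a(\sqrt\opL)e^{-i\sqrt\opL}$ equals $\sum_\lambda\lambda^{-(d-1)/2}W_\lambda$. The sum runs over large dyadic $\lambda$, and the cutoffs $\chi=\chi_\lambda$ are uniform bumps. By left-invariance it suffices to test on an atom $f$ centred at $0$. Choose $\tilde\chi\in C_c^\infty(\RR^+)$ equal to $1$ on the supports of the $\chi_\lambda$. The kernel of $\tilde\chi(\sqrt\opL)$ is a Schwartz function, so cancellation gives $\|\tilde\chi(\sqrt\opL/\lambda)f\|_1\lesssim\min\{1,\lambda\varrho\}$. By Propositions \ref{prp:up} and \ref{prp:atom},
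\[
\lambda^{-(d-1)/2}\|W_{\lambda,T}f\|_1\lesssim
\begin{cases}
T^{\alpha/2}\lambda\ell&\text{if }\lambda\ell<1,\\
\min\{T^{\alpha/2},\,T^C(\lambda\ell)^{-1/4}\}&\text{if }\lambda\ell\ge1.
\end{cases}
\]
The sum over $\lambda$ is $O(T^{\alpha/2}\log2T)$, which is summable over dyadic $T$. This proves the $H^1\to L^1$ bound, in terms of finitely many seminorms of $a$.

For $1<p<2$ and $a\in S^{-s_p}$, consider the analytic family
\[
a(\sqrt\opL)(1+\opL)^{(s_p-ws_1)/2}e^{-i\sqrt\opL}.
\]
It is bounded on $L^2$ for $\Re w=0$. It is bounded from $H^1$ to $L^1$ for $\Re w=1$, with polynomial growth in $\Im w$. Analytic interpolation \cite{FeS,CW} at $w=2/p-1$ gives the $L^p$-bound, and duality covers $p>2$. The sine term reduces to this case once its low frequencies are removed by (F5).
\end{proof}

\section{Computation of the exponent}\label{s:alpha}

\begin{proof}[Proof of Theorem \ref{thm:alpha}]
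We estimate $\int\cM^{1/2}$ over the shell $|\mu|\simeq T$, for large $T$. By (F2) and \eqref{eq:J}, $\cM(\mu)$ is controlled by the values $|\cJ(1,\xi,s\mu)|$ with $|\xi|\le1$, $s\in[1/2,1]$ and $s\mu$ nonresonant. Our upper bounds are stable under such dilations. So in proving them we may assume that $\mu$ is nonresonant. Let $x=S_\mu\xi$; its components in an eigenbasis of $A_\mu$ are $O(\jb{a_j}^{-1})$.

(i) With $\mathcal R=(w-A_\mu)^{-1}$,
\[
\partial_\nu^2F_\mu=\frac1{\pi i}\oint w\cot w\;\mathcal RA_\nu\mathcal RA_\nu\mathcal R\,dw,
\]
where the contour lies at distance $c_*/2$ from the spectrum. On it $|w\cot w|\lesssim1+|w|$ and
\[
\frac{(1+|w|)^{1/2}}{\jb{a_j}\,|w-a_j|\,|w-a_k|^{1/2}}\lesssim\big(\jb{a_j}|w-a_j||w-a_k|\big)^{-1/2}\lesssim(\jb{a_j}+\jb{a_k})^{-1/2}.
\]
Let $\vartheta(a)=a\jb a^{-1/2}$ and $\Theta(\mu)=\vartheta(A_\mu)$. The divided differences of $\vartheta$ at $a,b$ are $\simeq(\jb a+\jb b)^{-1/2}$. Hence
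\[
|H\nu\cdot\nu|\lesssim\sum_{j,k}\frac{|(A_\nu)_{jk}|^2}{\jb{a_j}+\jb{a_k}}\simeq\|\partial_\nu\Theta\|_{HS}^2 .
\]
The map $\Theta$ is injective and semialgebraic. So, for measurable $\Omega$, \eqref{eq:J} gives
\begin{equation}\label{eq:vol}
\int_\Omega\cM^{1/2}\lesssim\operatorname{vol}_{d_2}(\Theta(\Omega))\ \sup_\Omega(\det\jb{A_\mu})^{-1/2}.
\end{equation}
On the shell, $\det\jb{A_\mu}\gtrsim T^{r_0}$ and $\|\Theta\|\lesssim T^{1/2}$. By (F3) the right-hand side is $O(T^{(d_2-r_0)/2})$.

(ii) The nonzero eigenvalues now have modulus $\simeq T$. Let $h(w)=(w\cot w-1)/w^2$ near them, and $h=0$ near $0$. As the rank is constant, $\phi=\frac12|x|^2-\frac12h(A)Ax\cdot Ax$. By Lemma \ref{lem:fc}, the last term is $O(1/T)$ on a small complex $g_{\mu,x}$-ball. So $H=O(g_{\mu,x}/T)$, and
\[
|\cJ(1,\xi,\mu)|\lesssim T^{-r_0-d_2}\det g_{\mu,x}.
\]

We work on the open cone of full measure where the number of distinct eigenvalues is maximal. There the $a_j$ are analytic, and the compression of $A_\nu$ to an eigenspace is the scalar $\partial_\nu a_j$. Let $\xi_0$ be the component of $\xi$ in $\ker J_\mu$, so that $x=\xi_0+O(1/T)$. Then
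\[
g_{\mu,x}(\nu)\simeq\mathfrak q(\nu)+\sum_{a_j\ne a_k}\frac{|(A_\nu)_{jk}|^2}{1+|a_j-a_k|},\qquad \mathfrak q(\nu)=|A_\nu\xi_0|^2+\sum_j|\partial_\nu a_j|^2 .
\]
The form $\mathfrak q$ is bounded. By a Vandermonde determinant, the $\partial_\nu a_j$ span the same linear forms as the traces in the statement. So the maximal rank of $\mathfrak q$ is $r_1$.

The function $\sum_jja_j$ is convex, being a sum of partial sums of the largest eigenvalues. Let $X$ be the Hessian of $\sum_jja_j+|\mu|^2/T$. As in \eqref{eq:Psi}, $g_{\mu,x}\lesssim\mathfrak q+X$. Since $X\ge I/T$, we get $\det g_{\mu,x}\lesssim T^{r_1}\det X$. On the shell, $X$ is the differential of a bounded injective map, so $\int\det X\lesssim1$. By the Cauchy--Schwarz inequality, $\int\cM^{1/2}\lesssim T^{(r_1-r_0)/2}$.

Conversely, fix $\xi$ and a small closed subcone on which $\mathfrak q$ has rank $r_1$ and no eigenprojection annihilates $\xi$. For large $T$, the points of this subcone in the shell are $M$-separated, and a fixed fraction of them are nonresonant. At these, Lemma \ref{lem:sep} and \eqref{eq:g} give
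\[
\cM\gtrsim T^{-r_0-d_2}\det g_{\mu,x}\gtrsim T^{r_1-r_0-2d_2}.
\]
Hence $\int\cM^{1/2}\gtrsim T^{(r_1-r_0)/2}$.

(iii) Let $b_1\ge b_2\geq0$ be the two largest eigenvalues. On the shell $b_1\ge cT$. For $1\le b\lesssim T$, let $\Omega_b$ be the part of the shell where $\jb{b_2}\simeq b$. Some principal $4\times4$ Pfaffian of $J_\mu$ is a nonzero quadratic form $\mathfrak p$, and $|\mathfrak p|\lesssim b_1b_2\lesssim Tb$ on $\Omega_b$. In suitable coordinates $\mathfrak p=\pm\mu_1^2+\mathfrak p'(\mu_2,\mu_3)$. So $\Omega_b$ lies within $O(\sqrt{Tb})$ of the surface $\mu_1\mathfrak p=0$. It is therefore covered by $O(T/b)$ balls of radius $\sqrt{Tb}$.

Replace $\vartheta$ on $[-cT,cT]$ by its linear interpolant. This changes $\Theta$ by $O(b^{1/2})$ on $\Omega_b$. The new map has Lipschitz constant $O(T^{-1/2})$ for the Hilbert--Schmidt norm. So the part of $\Omega_b$ in one ball has $\Theta$-image of diameter $O(b^{1/2})$, and hence of volume $O(b^{3/2})$ by (F3). Since $\det\jb{A_\mu}\gtrsim(Tb)^2$, \eqref{eq:vol} gives $\int_{\Omega_b}\cM^{1/2}\lesssim b^{-1/2}$. Summing over dyadic $b$ gives $\alpha\le0$.

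(iv) The Jacobian of a direct product is the product of the Jacobians. Each of these is homogeneous in its own variable $\xi$, and $V(2T)\simeq V(T)$ by \eqref{eq:alpha}. The claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:low}]
Since $r_0\ge2$, Theorem \ref{thm:alpha}(i) and (iii) give $\alpha\le0$ unless $d_2=3$ and every nonzero $J_\mu$ has rank $2$. In that case the $J_\mu$ form a $3$-dimensional space of decomposable bivectors. Such a space is either $e\wedge E$ with $e\perp E$, or $\Lambda^2E$, where $\dim E=3$.

In the first case $J_\nu x\in\RR e$ for $x\in\ker J_\mu$. So $r_1\le2$ and $\alpha\le0$. The second case occurs exactly when $G\cong N_{3,2}\times\RR^n$. In suitable coordinates $J_\nu x=\nu\times x$ on $E$, and $\nu\mapsto(\nu\times\mu,\nu\cdot\mu)$ has rank $3$. So $\alpha=1/2$. Theorem \ref{thm:main}(i) concludes the proof.
\end{proof}

\end{document}
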